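\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=0.9in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wt}{\widetilde}
\newcommand{\RS}{\Pi\otimes\widetilde{\Pi}}
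\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title[Sharp mean value theorems for PGL(2) and PGL(3)]{Sharp Mean Value Theorems and Critical Zeros for twisted $\mathrm{PGL}(2)$ and $\mathrm{PGL}(3)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a cuspidal automorphic representation of $\mathrm{PGL}_r(\mathbb A_\Q)$, $r\in\{2,3\}$. We evaluate the mean square of $L(1/2+it,\Pi\times\chi)$ times a Dirichlet polynomial of length $(TQ)^\theta$, smoothly averaged over $t\asymp T$ and the primitive characters of conductor $\asymp Q$, with error $O((TQ)^{r/2+\theta+\epsilon})$. No hypothesis is placed on $\Pi$, and the coefficients enter only through their $\ell^2$-norm. For $r=3$ this improves the error $(TQ)^{7/4+\theta/2}$ of Conrey, Kwan, Lin and Turnage-Butterbaugh, and extends their range $T\le Q^{1/3-\epsilon}$ to $T\le Q^{1-\epsilon}$. A positive proportion of critical zeros follows in the larger range, for every $\Pi$.

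The theorem allows arithmetic weights on the moduli, and its exponent $3/2$ cannot be lowered. For the weight $q/\phi(q)$ and $\Pi$ of level one, we find a further main term of order $Q^{3/2}T^{1/2}$, proportional to $\zeta(1/2)L(1/2,\RS)$, which the CFKRS recipe does not predict.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Zeros of $L$-functions}

A basic test of our understanding of an $L$-function is whether we can place a positive proportion of its zeros on the critical line. For $\zeta(s)$ this was first done by Selberg \cite{Sel}. Levinson \cite{Lev} obtained the proportion $1/3$ and Conrey \cite{Con} obtained $2/5$. Recently a pair correlation argument has given more than $2/3$; see \cite{AF,Lam}.

No result of this kind is known for a single cuspidal $L$-function of degree three. Conrey, Iwaniec and Soundararajan \cite{CIS13} therefore averaged over Dirichlet twists. Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} carried this out without the Generalized Ramanujan Conjecture. They obtained a positive proportion up to height $Q^\varpi$ for $\varpi<1/3$, and the proportion $1/9$ for small $\varpi$. Their representation must be self-dual or satisfy a fourth moment bound, called Hypothesis $(\Pi^4)$.

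Write $\mathcal A_0(\mathrm G_r)$ for the set of cuspidal automorphic representations of $\mathrm{PGL}_r(\mathbb A_\Q)$, and $\fq$ for the conductor of $\Pi$. Our mean value theorem has the following consequence.

\begin{cor}\label{cor:intro}
Let $\Pi\in\mathcal A_0(\mathrm G_3)$ be arbitrary and let $0<\varpi<1$. Let $\chi$ run over the primitive characters of conductor $q\le Q$ with $(q,\fq)=1$. As $Q\to\infty$, a positive proportion of the nontrivial zeros of the functions $L(s,\Pi\times\chi)$ with $|\im s|\le Q^\varpi$ lie on the critical line. For small $\varpi$ the proportion is at least $1/9$.
\end{cor}

\subsection{Mean value theorems}

Let $\Pi\in\mathcal A_0(\mathrm G_r)$, $r\in\{2,3\}$, have Dirichlet coefficients $\lambda(n)$. We use the test functions of \cite{CKLT}. Thus $W$ is a fixed smooth function supported on $[1,2]$. The function $\eta:\R\to[0,1]$ is supported on $[T/2-\Delta,T+\Delta]$, equals $1$ on $[T/2,T]$, and satisfies $\eta^{(j)}\ll_j\Delta^{-j}$, where $(TQ)^{\epsilon}\le\Delta\le T$.

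We call a weight $w(q)=\prod_{p\mid q}w_p$ \emph{admissible} if $w_p=0$ for $p\mid\fq$ and
\[
\|w\|_\epsilon:=\prod_p\big(1+2|w_p-1|p^{-\epsilon}\big)<\infty\qquad\text{for every }\epsilon>0 .
\]
The weight in \cite{CKLT} is $\one_{(q,\fq)=1}$. For $\fa\in\{0,1\}$, put
\begin{align*}
\mathcal M^\fa_{\alpha,\beta}(h,k):=\sum_q w(q)W\Big(\frac qQ\Big)&\sumstar_{\substack{\chi\,(q)\\ \chi(-1)=(-1)^\fa}}\chi(h)\overline\chi(k)\\
&\cdot\int_\R\eta(t)L(\tfrac12+\alpha+it,\Pi\times\chi)L(\tfrac12+\beta-it,\wt\Pi\times\overline\chi)\Big(\frac hk\Big)^{-it}dt,
\end{align*}
where the asterisk restricts to primitive characters. For $\chi$ of parity $\fa$, let
\[
\gamma_\fa(s):=\frac{L_\infty(1-s,\wt\Pi\times\overline\chi)}{L_\infty(s,\Pi\times\chi)},\qquad \wt\gamma_\fa(s):=\overline{\gamma_\fa(\overline s)},\qquad
\mathcal L^{(q)}_{\alpha,\beta}(h,k):=\sum_{\substack{mh=nk\\(mn,q)=1}}\frac{\lambda(m)\overline{\lambda(n)}}{m^{1/2+\alpha}n^{1/2+\beta}},
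\]
the last series being continued analytically. Let $\phi^*(q)$ count the primitive characters modulo $q$. The prediction of \cite{CFKRS} for $\mathcal M^\fa_{\alpha,\beta}(h,k)$ is
\begin{align*}
\mathcal C^\fa_{\alpha,\beta}(h,k):=\frac12\sum_{(q,hk)=1}&w(q)W\Big(\frac qQ\Big)\phi^*(q)\int_\R\eta(t)\Big\{\mathcal L^{(q)}_{\alpha,\beta}(h,k)\\
&+(\fq q^r)^{-\alpha-\beta}\gamma_\fa(\tfrac12+\alpha+it)\wt\gamma_\fa(\tfrac12+\beta-it)\mathcal L^{(q)}_{-\beta,-\alpha}(h,k)\Big\}dt .
\end{align*}
We write $\cE^\fa:=\mathcal M^\fa-\mathcal C^\fa$ and $\cE:=\cE^0+\cE^1$.

The main theorem of \cite{CKLT} treats even characters, with a smoothed form of $\mathcal C^0$ as the main term. The error, summed against $\lambda_h\overline{\lambda_k}/\sqrt{hk}$ over $h,k\le(TQ)^\theta$, is shown to be
\begin{equation}\label{old}
\ll (TQ)^{1+r/4+\theta/2+\epsilon}
\end{equation}
for $T\le Q^{1/3-\epsilon}$ if $r=3$, and for $T\le Q^{1-\epsilon}$ if $r=2$. It is assumed either that $\lambda_h\ll h^\epsilon$, or that both $(\lambda_h)$ and $(\lambda(n))$ satisfy fourth moment bounds. Our main result is as follows.

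\begin{thm}\label{thm:main}
Let $r\in\{2,3\}$ and $\Pi\in\mathcal A_0(\mathrm G_r)$. Fix $\theta\ge0$ and an admissible weight $w$. Let $TQ$ be large and $\alpha,\beta\ll1/\log TQ$. For all complex numbers $\lambda_h$, we have
\begin{equation}\label{new}
\sum_{h,k\le(TQ)^\theta}\frac{\lambda_h\overline{\lambda_k}}{\sqrt{hk}}\,\cE_{\alpha,\beta}(h,k)\ \ll\ \frac T\Delta\,(TQ)^{r/2+\theta+\epsilon}\sum_{h\le (TQ)^\theta}\frac{|\lambda_h|^2}h .
\end{equation}
The same bound holds for $\cE^0$ and for $\cE^1$ with $T/\Delta$ replaced by $T$.
\end{thm}

\begin{rem}
The main term has size about $TQ^2$, and \eqref{old} is the geometric mean of $TQ^2$ and $T(TQ)^{r/2+\theta}$. So for a single parity we square the saving of \cite{CKLT}. For both parities together and $\Delta\ge T^{1-\epsilon}$, the error is the length of the approximate functional equation times that of the Dirichlet polynomial. We then have an asymptotic formula when
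\[
(TQ)^{\theta+\epsilon}\le (Q/T)^{1/2}\quad(r=3),\qquad\qquad (TQ)^{\theta+\epsilon}\le Q\quad(r=2).
\]
This is the whole range in which the hybrid large sieve gives an upper bound of Lindel\"of strength. For $r=2$, $\theta=0$ and $T=Q^\epsilon$, the error $Q^{1+O(\epsilon)}$ is the square root of the size of the family.
\end{rem}

For $r=3$ the corresponding error is $Q^{3/2+O(\epsilon)}$, and one asks whether square-root cancellation holds here too. In general it does not. To describe the obstruction, let $\wt W$ be the Mellin transform of $W$, and put
\begin{gather}
\fX_\fa(u,t):=\gamma_\fa(\tfrac{1+u}2+it)\,\wt\gamma_\fa(\tfrac{1+u}2-it),\qquad
\mathcal H_v(t):=\frac{\Gamma(1-v)}{2\pi}\sum_\pm\frac{\Gamma(v/2\pm it)}{\Gamma(1-v/2\pm it)},\nonumber\\
J_\tau(t):=\frac12\int\mathcal H_{3\tau-1}(t-y)\,(\fX_0+\fX_1)(\tau,y)\,dy.\label{defJ}
\end{gather}
The path is the real line, indented if necessary within $|\im y|\le1/8$ so that the poles of $\gamma_\fa$ lie below it and those of $\wt\gamma_\fa$ above it.

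\begin{thm}\label{thm:sec}
Let $\Pi\in\mathcal A_0(\mathrm G_3)$ have conductor $1$, and let $w(q)=q/\phi(q)$ and $\Delta=T/4$. Let $|\alpha|\asymp1/\log TQ$ and $\tau:=1/2-\alpha$. Then
\begin{align*}
\cE_{\alpha,\alpha}(1,1)=\wt W(3\tau)Q^{3\tau}\,\frac{\zeta(2-3\tau)}{2\zeta(3\tau)}\,L(1-\tau,\RS)\,\fA(\tau)\int_\R\eta(t)J_\tau(t)\,dt
+O\big(Q^{11/8+\epsilon}T^{13/8+\epsilon}\big),
\end{align*}
where $\fA(\tau)$ is the absolutely convergent Euler product \eqref{defA}.
\end{thm}

\begin{cor}\label{cor:opt}
In Theorem \ref{thm:sec}, let $\Pi$ be the symmetric square lift of a holomorphic or Maass Hecke cusp form for $\mathrm{SL}_2(\mathbb Z)$. Let $W\ge0$ be nonzero and $T\le Q^{1/10}$. There is a constant $c>0$ such that for $\alpha\ll1/\log Q$, including $\alpha=0$,
\[
\cE_{\alpha,\alpha}(1,1)=-(c+o(1))L(\tfrac12+\alpha,\RS)\,Q^{3/2-3\alpha}\int_\R\eta(t)t^{-1/2-3\alpha}dt+O(Q^{3/2-1/100}T^{1/2}).
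\]
In particular, $|\cE_{\alpha,\alpha}(1,1)|\gg Q^{3/2}T^{1/2}(\log Q)^{-O(1)}$ for $\alpha=1/\log Q$. Hence for $r=3$ the exponent $3/2$ in Theorem \ref{thm:main} cannot be lowered.
\end{cor}

\subsection{Levinson's method}

For a mollifier whose length is the $\vartheta$-th power of the conductor, Levinson's method gives the proportion
\[
\kappa(\vartheta):=\sup\Big\{1-\frac1R\log\Big(1+\frac1\vartheta\int_0^1\!\!\int_0^1\big(f(y)P_1'(x)+\vartheta f'(y)P_1(x)\big)^2dx\,dy\Big)\Big\}.
\]
Here $R>0$ and $f(y)=e^{Ry}P_2(y)$, and the real polynomials $P_1,P_2$ satisfy $P_1(0)=0$, $P_1(1)=P_2(0)=1$ and $P_2'(y)=P_2'(1-y)$. By \cite{CFKLT}, we have $\kappa(\vartheta)>0$ for all $\vartheta>0$, and $\kappa(1/6)>1/9$.

\begin{cor}\label{cor:lev}
The proportion in Corollary \ref{cor:intro} is at least $\kappa\big(\frac{1-\varpi}{6(1+\varpi)}\big)-o(1)$. For $\Pi\in\mathcal A_0(\mathrm G_2)$ and any $\varpi>0$, the corresponding proportion is at least $\kappa\big(\frac1{2(1+\varpi)}\big)-o(1)$.
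\end{cor}

The gain here lies in the range of heights and in the absence of hypotheses. At small heights, pair correlation can be expected to give a better constant. However, for $r=3$ the large sieve supplies the bandwidth $b=(2+\varpi)/(3+3\varpi)$, and the bound $2-1/b-b/3$ of \cite[Remark 6.1]{AF} is then negative for $\varpi>0.54$.

\subsection{The large sieve and two reflections: sketch of the argument}

As in the Asymptotic Large Sieve of \cite{CIS12,CIS19}, we replace a congruence $m\equiv n\ (d)$ by one to the complementary modulus. Orthogonality of primitive characters modulo $q=cd$ carries a factor $\mu(c)$, and switching is useful only for small $c$. Earlier treatments split the sum at $c=C$ and balance the two parts. This is the source of the geometric mean in \eqref{old}.

We make no such split. We study a double Dirichlet series $Z(u,v)$, in which $u=\alpha+\beta$ and the conductor is weighted by $q^{-1-v}$. The functional equation acts by the reflection $(u,v)\mapsto(-u,v+ru)$. The product $\zeta(1+v)\zeta(1+v+ru)$ is invariant under it, and multiplying $Z$ by this product cancels $\mu(c)$ in both halves of the approximate functional equation. What remains is a sum over $c\mid(mn)^\infty$, which can be absorbed into the coefficients in the large sieve. The fourth moment hypotheses disappear because we apply Cauchy's inequality in the form \eqref{conv}.

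For Theorem \ref{thm:sec} we read divisor switching as a second reflection, $(u,v)\mapsto(u+v,-v)$. For $r=3$ the two reflections generate the Weyl group of type $G_2$. The CFKRS terms come from the polar lines $v=1$ and $v+3u=1$. The second reflection sends the latter to $3u+2v=1$, which meets $u=0$ at $v=1/2$ and produces the term $Q^{3/2}$.

\subsection{Related work and limitations}

The use of a group of functional equations follows Diaconu, Goldfeld and Hoffstein \cite{DGH}. Theorem \ref{thm:sec} is a unitary counterpart of the term $X^{3/4}$ in the cubic moment of quadratic $L$-functions, established by Diaconu and Whitehead \cite{DW}. Baluyot and \v Cech \cite{BC} introduced the analogue of $Z$ for Dirichlet $L$-functions and conjectured its continuation. Zeta factors are used to clear denominators of such series in \cite{Ce}. The functional equation is applied after divisor switching in \cite{CLMR}. That the generic terms should be bounded by the length of the sum is visible in the sketch in \cite[Section 2.1]{Sh}.

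We do not prove a lower bound for the weight $w=1$; see Remark \ref{rem:w}. Unlike \cite{CKLT}, we treat only the pair $(\Pi,\wt\Pi)$ and do not track the dependence on $\Pi$.

\subsection{Outline}
Sections \ref{s:not}--\ref{s:pre} contain background, and Sections \ref{s:ls}--\ref{s:ds} bound the off-diagonal terms. Theorem \ref{thm:main} is proved in Section \ref{s:mds}, Theorem \ref{thm:sec} and Corollary \ref{cor:opt} in Section \ref{s:sec}, and the results on zeros in Section \ref{s:lev}.

\section{Notation and conventions}\label{s:not}

Implied constants may depend on $\Pi$, $\theta$, $\epsilon$, and the constants attached to the test functions. In Section 1 they may also depend on $w$. The exponent $A$ is arbitrarily large. We write $U\preceq V$ for $U\ll_\epsilon\cY^\epsilon V$, where $\cY\geq2$ bounds all the parameters and summation variables in the statement at hand. A factor is of \emph{moderate growth} if it is polynomially bounded in the imaginary parts of the complex variables, locally uniformly in their real parts.

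We write $\|a\|$ for the $\ell^2$-norm, $\delta_e$ for the indicator of $\{e\}$, and $o_p$ for the $p$-adic valuation. If $a$ and $c$ are supported on $[1,\cY]$, then Cauchy's inequality and the divisor bound give
\begin{equation}\label{conv}
\|a*c\|^2\le\sum_{h,m}(1*1)(hm)\,|a_h|^2|c_m|^2\preceq\|a\|^2\|c\|^2 .
\end{equation}

\section{Preliminaries}\label{s:pre}

For $J,U\ge1$ and a positive integer $k$, the hybrid large sieve states that
\begin{equation}\label{HLS}
\sum_{\substack{j\le J\\ k\mid j}}\ \sumstar_{\psi\,(j)}\int_{-U}^U\Big|\sum_{n\le N}c_n\psi(n)n^{-it}\Big|^2dt\ll\Big(\frac{J^2U}k+N\Big)\|c\|^2 .
\end{equation}
Gallagher's proof \cite{Gal} for $k=1$ applies unchanged, since the reduced fractions with these denominators are $k/J^2$-spaced.

\subsection{Hecke combinatorics}

Write $L_p(s,\Pi)=\prod_i(1-\alpha_i(p)p^{-s})^{-1}$ and $L_\infty(s,\Pi\times\chi)=\prod_i\Gamma_\R(s+\mu_{i,\fa})$. By \cite{KS,BB}, we have $|\alpha_i(p)|\le p^{5/14}$ and $\re\mu_{i,\fa}\ge-5/14$, and the same holds for every Dirichlet twist of $\Pi$.

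Let $\sA$ be completely multiplicative with $\sA(p)=\max(1,\max_i|\alpha_i(p)|)$. For $p\nmid\fq$ the parameters are permuted by $\alpha\mapsto1/\overline\alpha$. As $r\le3$, at most one has modulus exceeding $1$, so $\sA(p)\le|\lambda(p)|+2$. Rankin--Selberg theory now gives
\begin{equation}\label{RSA}
\sA(p)\le p^{5/14},\qquad\sum_n\sA(n)^2n^{-\sigma}<\infty\quad(\sigma>1).
\end{equation}
Put $\lambda^\circ(n):=\lambda(n)/\sqrt n$, and let $\mu_\Pi(n)$ be the coefficients of $1/L(s,\Pi)$. Then $\lambda(n)\ll n^\epsilon\sA(n)$ and $\mu_\Pi(p^j)\ll\sA(p)$, with $\mu_\Pi(p^j)=0$ for $j>r$.

Let $X=p^{-1-u}$ with $\re u>-2/7$, and set $\lambda(p^j)=0$ for $j<0$. For $j\in\mathbb Z$ define
\[
n_j(X):=\sum_{k\ge0}\lambda(p^{j+k})\overline{\lambda(p^k)}X^k,\qquad c_p(j;u):=X^{j/2}n_j(X).
\]
For $|Y|=1$ we have
\[
\Lambda_p(Y;u):=\sum_jc_p(j;u)Y^j=\prod_i(1-\alpha_iX^{1/2}Y)^{-1}(1-\overline{\alpha_i}X^{1/2}Y^{-1})^{-1}.
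\]
Let $p\nmid\fq$ and $\mathsf L_p(X):=\prod_{i,j}(1-\alpha_i\overline{\alpha_j}X)^{-1}$. If $r=2$ then $n_0=(1-X^2)\mathsf L_p$.

Suppose that $r=3$. Write $\lambda=\lambda(p)$, and let a tilde on a local quantity interchange $\lambda$ and $\overline\lambda$. The Hecke recurrence gives
\begin{equation}\label{rec}
n_{-j}=X^j\wt n_j,\qquad n_j-\lambda n_{j-1}+\overline\lambda n_{j-2}-n_{j-3}=0\qquad(j\ge1).
\end{equation}
The quotients $N_j:=n_j/\mathsf L_p$ are polynomials. By \cite[Sections 3.4 and 13]{CKLT},
\begin{equation}\label{N01}
N_0=(1-X^3)^2-|\lambda|^2X^2(1-X)^2,\qquad N_1=(1-X)^2(1+X)\big(\lambda(1+X+X^2)-\overline\lambda^2X\big).
\end{equation}
Hence \eqref{rec} shows that $N_j\ll\sA(p)^j$ for $0\le j\le3$ whenever $\sA(p)|X|\le1$.

\subsection{Test functions}

Let $B\ge0$ and $1\le\Theta\le T$. The class $\cS_B(T,\Theta)$ consists of pairs $\boldsymbol\eta=(\eta_0,\eta_1)$ of functions holomorphic on $|\im t|\le B$ such that, for $|y|\le B$ and all $j,A\ge0$,
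\begin{gather}
\int_\R|\eta_\fa^{(j)}(t+iy)|(1+|t|)^{j-1}(1+|t|/T)^A\,dt\ll_{j,A}\Theta^{\max(j-1,0)}\log2T,\label{Sa}\\
(\eta_0-\eta_1)(t+iy)\ll_A(1+|t|/\Theta)^{-A}\log2T.\label{Sb}
\end{gather}
Note that \eqref{Sa} implies $\eta_\fa(t+iy)\ll(1+|t|/T)^{-A}\log 2T$. To such a pair we attach the function
\[
F(x):=\frac12\sum_\fa\operatorname{sgn}(x)^\fa\int_\R\eta_\fa(t)|x|^{-it}dt\qquad(x\in\R^\times).
\]

\begin{lem}\label{lem:test}
Let $\boldsymbol\eta\in\cS_B(T,\Theta)$.
\begin{enumerate}
\item For real $\xi\ne0$, we have $\partial_\xi^jF(e^\xi)\ll_j(1+\Theta/|\xi|)^j\min(T,|\xi|^{-1})e^{-B|\xi|}\log2T$.
\item Let $\re z=-\sigma$ with $0\le\sigma\le2B$, and put $\boldsymbol\eta\fX_z:=(\eta_\fa\fX_\fa(z,\cdot))_\fa$. Then $T^{-r\sigma}\boldsymbol\eta\fX_z\in\cS_{\sigma/2}(T,\Theta)$, with constants of moderate growth in $z$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Shifting the contour shows that $f(\xi)=e^{\pm B\xi}F(e^\xi)$ is the Fourier transform of $\varphi(t)=\frac12(\eta_0+\eta_1)(t\mp iB)$. Thus $|\xi^jf^{(j)}|$ and $|\xi^{j+1}f^{(j)}|$ are bounded by the $L^1$-norms of $\partial^j(t^j\varphi)$ and $\partial^{j+1}(t^j\varphi)$. By \eqref{Sa}, these are $O(T\Theta^j\log2T)$ and $O(\Theta^j\log2T)$.

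(2) Since $\re\mu_{i,\fa}\ge-5/14$, the function $\fX_\fa(z,t)$ has no poles in $|\im t|\le\sigma/2+1/8$. On $|\im t|\le\sigma/2$, Stirling's formula gives
\[
\partial_t^j\fX_\fa(z,t)\ll(1+|z|)^{O_j(1)}(1+|t|)^{r\sigma-j}.
\]
Leibniz's rule then yields \eqref{Sa}.

Twisting by the sign character changes only the one-dimensional summands of the Langlands parameter of $\Pi_\infty$. Each of them contributes to $\fX_0/\fX_1$ a factor
\[
\Big(\tan\tfrac\pi2(\tfrac{1+z}2+it+\nu)\,\tan\tfrac\pi2(\tfrac{1+z}2-it-\nu)\Big)^{\pm1}
\]
with $\nu$ fixed. This is $1+O(e^{-|t|})$ once $|t|$ exceeds a large multiple of $1+|z|$. Now \eqref{Sb} follows from $\eta_0\fX_0-\eta_1\fX_1=(\eta_0-\eta_1)\fX_0+\eta_1(\fX_0-\fX_1)$.
\end{proof}

\section{The large sieve and the functional equation}\label{s:ls}

In this section $V\in C_c^\infty(0,\infty)$ is fixed, $a$ is supported on $[1,H]$, and $\mathbf a:=\lambda^\circ*a$. For any sequence $c$, put
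\[
S_c(\psi,t):=\sum_nc(n)\psi(n)n^{-it}V(n/N).
\]

\begin{lem}\label{lem:refl}
For $J,U\ge1$, we have
\[
\sum_{\substack{j\le J\\k\mid j}}\ \sumstar_{\psi\,(j)}\int_{-U}^U|S_{\mathbf a}(\psi,t)|^2dt\preceq JU\Big(\frac Jk+N^{1-2/r}H^{2/r}\Big)\|a\|^2 .
\]
\end{lem}

\begin{proof}
Write $n=m_0mh$ with $m_0\mid\fq^\infty$ and $(m,\fq)=1$. Since $\sum|\lambda^\circ(m_0)|<\infty$, we may fix $m_0$. Localize $m$ by a smooth dyadic weight $V_0(m/M)$. Then $h\le H_1$ for some $H_1\ll\min(H,N/M)$. Mellin inversion removes $V(n/N)$, at the cost of a shift in $t$ against a rapidly decaying weight. It remains to bound the mean square of
\[
S_M(\psi,t)\sum_{h\le H_1}a_h\psi(h)h^{-it},\qquad S_M(\psi,t):=\sum_{(m,\fq)=1}\lambda^\circ(m)\psi(m)m^{-it}V_0(m/M).
\]

Let $L^{(\fq)}$ denote an $L$-function with the factors at $p\mid\fq$ removed. Then $L^{(\fq)}(s,\Pi\times\psi)$ is entire and equals $\gamma(s,\psi)L^{(\fq)}(1-s,\wt\Pi\times\overline\psi)$. The conductor of $\Pi\times\psi$ is at most $\fq j^r$ by \cite{BH}. By the bounds on the local parameters, $\gamma(s,\psi)$ is holomorphic for $\re s\le1/2$, and is $O((j(1+|s|))^{r(1/2-\re s)})$ in vertical strips there.

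Insert this in the Mellin integral for $S_M$, and put $M':=(JU)^r/M$. The dual terms with $m>M'\cY^\epsilon$ are negligible, as one sees by moving the contour far to the left. For the others, we move it back to the critical line. After complex conjugation we obtain
\[
|S_M(\psi,t)|\ll\int_\R|\wt V_0(iy)|\,\Big|\sum_{\substack{m\le M'\cY^\epsilon\\(m,\fq)=1}}\lambda^\circ(m)\psi(m)m^{-it-iy}\Big|\,dy+\cY^{-A}.
\]
Use this bound if $M'<M$, and the definition of $S_M$ otherwise. The lemma follows from \eqref{HLS}, \eqref{conv} and \eqref{RSA}, because
\[
H_1\min(M,M')\le H_1M^{1-1/r}(M')^{1/r}=JUH_1M^{1-2/r}\ll JUN^{1-2/r}H^{2/r}.\qedhere
\]
\end{proof}

Divisor switching will introduce greatest common divisors, divisor sums and imprimitive characters. The next lemma deals with all three.

\begin{lem}\label{lem:clos}
There are numbers $\nu(g)\ge0$ with $\sum_{g\le\cY}\nu(g)^2\preceq\|a\|^2$ such that the following holds. Let $|\gamma_c|\le1$ be supported on square-free $c\le C$, and put $\mathbf a'(n):=\mathbf a(gn)\sum_{c\mid n}\gamma_c$. Then
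\[
\sum_{\substack{j\le J\\k\mid j}}\ \sum_{\psi\,(j)}\int_{-U}^U|S_{\mathbf a'}(\psi,t)|^2dt\preceq\nu(g)^2\,JU\Big(\frac Jk+CN^{1-2/r}H^{2/r}\Big).
\]
\end{lem}

\begin{proof}
Say that a sequence has \emph{type} $(H,\nu)$ if on $[1,\cY]$ it equals $\sum_{e\le\cY}\delta_e*\lambda^\circ*a^{(e)}$, where each $a^{(e)}$ is supported on $[1,H]$ and $\sum_e\|a^{(e)}\|\preceq\nu$. By Minkowski's inequality, Lemma \ref{lem:refl} holds for such a sequence with $\|a\|$ replaced by $\nu$. We follow the type through three operations.

\emph{Dilation.} We have
\[
\mathbf a(gn)=\sum_{g_1g_2=g}\ \sum_{\substack{hm=n\\(h,g_2)=1}}a_{g_1h}\lambda^\circ(g_2m).
\]
The product $\prod_i(1-\alpha_ix)\sum_{j\geq0}\lambda(p^{l+j})x^j$ is a polynomial of degree less than $r$, whose $x^j$-coefficient is $O((l+1)^2\sA(p)^{l+j})$. Hence $m\mapsto\lambda^\circ(g_2m)$ is the convolution of $\lambda^\circ$ with a sequence of $\ell^1$-norm $\preceq\sA(g_2)g_2^{-1/2}$. So $n\mapsto\mathbf a(gn)$ has type $(H,\nu(g))$, where
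\[
\nu(g):=\sum_{g_1g_2=g}\frac{\sA(g_2)}{\sqrt{g_2}}\Big(\sum_h|a_{g_1h}|^2\Big)^{1/2}.
\]
The bound for $\sum\nu(g)^2$ follows from \eqref{conv}, \eqref{RSA} and the divisor bound.

\emph{Multiplication by $\sum_{c\mid n}\gamma_c$.} Consider one term $\delta_e*\lambda^\circ*a^{(e)}$, with $n=emh$. Then $c\mid n$ if and only if $c':=c/(c,eh)$ divides $m$. The identity $L_p-1=L_p(1-L_p^{-1})$ gives
\[
\lambda^\circ(m)\one_{c'\mid m}=\mu(c')\sum_{\substack{fm'=m\\ \operatorname{rad}(f)=c'}}\frac{\mu_\Pi(f)}{\sqrt f}\lambda^\circ(m').
\]
Write $f=f_1f_2$, with $f_1\le C$ square-free, $f_2$ square-full and $(f_1,f_2)=1$. Our term becomes $\sum_{f_2}\mu_\Pi(f_2)f_2^{-1/2}\,\delta_{ef_2}*\lambda^\circ*a^{(e,f_2)}$, where
\[
|a^{(e,f_2)}(n)|\preceq\sum_{hf_1=n,\ f_1\le C}|a^{(e)}_h\lambda^\circ(f_1)| .
\]
Thus $a^{(e,f_2)}$ is supported on $[1,HC]$, and has norm $\preceq\|a^{(e)}\|$ by \eqref{conv}. Moreover
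\[
\sum_{f_2\le\cY}|\mu_\Pi(f_2)|f_2^{-1/2}\le\cY^\epsilon\prod_p\big(1+O(\sA(p)p^{-1-\epsilon})\big)\preceq1.
\]
So $\mathbf a'$ has type $(HC,\nu(g))$.

\emph{Restriction to $(n,j_0)=1$.} This acts on each factor of a convolution. It replaces $\lambda^\circ$ by its convolution with a sequence of $\ell^1$-norm at most $\prod_{p\mid j_0}8$, so it preserves the type.

Finally, write $j=j_0j_1$, where $j_1$ is the conductor of $\psi$. For fixed $j_0$ we have $j_1\le J/j_0$, and $k/(k,j_0)$ divides $j_1$. Hence the sum in the lemma is
\[
\preceq\nu(g)^2\sum_{j_0\le J}\frac{JU}{j_0}\Big(\frac{J(k,j_0)}{j_0k}+N^{1-2/r}(HC)^{2/r}\Big),
\]
which suffices.
\end{proof}

\section{The $\mathcal U$-sum: divisor switching}\label{s:ds}

Let $a$ and $b$ be supported on $[H,2H)$ and $[K,2K)$. Put $\mathbf a=\lambda^\circ*a$, $\mathbf b=\overline{\lambda^\circ}*b$, and
\[
\mathcal N(a,b):=\sqrt{HK}\,(H/K+K/H)^{1/(2r)}\|a\|\|b\|.
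\]
For smooth functions $V_1,V_2,V_3$ supported on $[1/2,2]$ and $M,N,Q\geq1$, define
\[
\mathcal U:=\sum_\pm\sum_{\pm m\ne n}\mathbf a(m)\mathbf b(n)V_1\Big(\frac mM\Big)V_2\Big(\frac nN\Big)F\Big(\pm\frac mn\Big)\sum_{c,q\ge1}w(q)V_3\Big(\frac{cq}Q\Big)\sumstar_{\chi\,(q)}\chi(\pm m)\overline\chi(n).
\]
The extra variable $c$ will come from a factor $\zeta(1+v)$.

\begin{prop}\label{prop:U}
Let $\boldsymbol\eta\in\cS_B(T,\Theta)$. Put $R:=\max(M,N)/\sqrt{HK}$ and $\varrho:=\min(M/N,N/M)^B$. Then
\[
\mathcal U\preceq\|w\|_\epsilon\,\Theta\,\varrho\,\mathcal N(a,b)\,\big(R+QTR^{1-2/r}\big).
\]
The implied constant depends polynomially on finitely many derivatives of the $V_i$.
\end{prop}

\begin{proof}
\emph{Step 1: orthogonality.} We have $w(q)=\sum_{e\mid q}\mu^2(e)\prod_{p\mid e}(w_p-1)$, and $\one_{e\mid q}=\sum_{f\mid e}\mu(f)\one_{(q,f)=1}$ for square-free $e$. Since $e\le2Q$, we may assume that $w(q)=\one_{(q,f)=1}$ with $f\le2Q$, at the cost of a factor $(2Q)^\epsilon\|w\|_\epsilon$.

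Next,
\begin{equation}\label{orth}
\sumstar_{\chi\,(q)}\chi(\pm m)\overline\chi(n)=\one_{(q,mn)=1}\sum_{d\mid(q,\,m\mp n)}\phi(d)\mu(q/d).
\end{equation}
The convolution of $1$ with $\mu\cdot\one_{(\cdot,fmn)=1}$ is the indicator of the divisors of $(fmn)^\infty$. So the sum over $c$, $q$ and $\chi$ in $\mathcal U$ equals
\[
\sum_{c\mid(fmn)^\infty}\ \sum_{\substack{d\mid m\mp n\\(d,fmn)=1}}\phi(d)V_3(cd/Q).
\]
Insert a smooth dyadic weight $V_0(d/D)$, with $D\le4Q$. Then $c\le C:=4Q/D$.

Replace $m,n$ by $gm,gn$ with $(m,n)=1$. The conditions on $d$ become $d\mid m\mp n$ and $(d,fg)=1$. The variable $c$ factors uniquely as $c_0c_1c_2$, where
\[
c_0\mid(fg)^\infty,\qquad c_1\mid m^\infty,\qquad c_2\mid n^\infty,\qquad(c_1c_2,fg)=1.
\]
We keep the conditions $c_i\le C$, and use Mellin inversion to replace $V_3(cd/Q)$ by $(cd)^{-iy}$. Powers of $1+|y|$ are harmless and will be suppressed. There are $\preceq1$ choices of $c_0$, and we fix one. The sums over $c_1$ and $c_2$ give a factor $\rho(m)\rho(n)$, where
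\[
\rho(m):=\sum_{\substack{c_1\mid m^\infty,\ c_1\le C\\(c_1,fg)=1}}c_1^{-iy}.
\]

\emph{Step 2: switching.} Write
\[
\phi(d)\one_{(d,fg)=1}=d\sum_{e\mid d}\mu(e)\frac{(e,fg)}e,\qquad\ell:=\frac{|m\mp n|}d .
\]
The sum over $d$ and $e$ becomes a sum over $e\le2D$ and $\ell\geq1$ with $e\ell\mid m\mp n$. Since $(m,n)=1$, this condition is detected by $\phi(j)^{-1}\sum_{\psi\,(j)}\psi(m)\overline\psi(\pm n)$, where $j:=e\ell$. The smooth weight is now
\[
\Phi_\ell(m,n):=V_1(gm/M)\,V_2(gn/N)\,F(\pm m/n)\,\big[d^{1-iy}V_0(d/D)\big]_{d=|m\mp n|/\ell}.
\]
It vanishes when $m\mp n=0$, so the condition $\pm m\ne n$ may be dropped.

\emph{Step 3: separation of variables.} Restrict to $L\le\ell<2L$, and put $U:=\max(M,N)/(gLD)$. Then $\Phi_\ell=0$ unless $U\gg1$. We claim that $\Phi_\ell(m,n)=\iint\widehat\Phi_\ell(t,t')(m/n)^{-it}n^{-it'}dt\,dt'$, with
\begin{equation}\label{Phi}
\widehat\Phi_\ell(t,t')\preceq\varrho D\,\frac{\min(T,U)}U\Big(1+\frac{|t|}{\Theta U}\Big)^{-A}(1+|t'|)^{-A}.
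\end{equation}
Use the coordinates $\xi=\log(m/n)$ and $\xi'=\log n$. The variable $\xi'$ lies in an interval of bounded length.

For the upper sign, $\xi$ lies in a set of measure $O(1/U)$ on which $|\xi|\gg1/U$. Lemma \ref{lem:test}(1) gives $\partial_\xi^i\partial_{\xi'}^{i'}\Phi_\ell\preceq\varrho D\min(T,U)(\Theta U)^i$, and \eqref{Phi} follows by partial integration.

For the lower sign, $U\asymp1$ and $\xi$ lies in an interval of bounded length. The product of the factors other than $F$ has derivatives of size $O(D)$. In the integral defining $F(-e^\xi)$, move the contour to $\im t=\pm B$, choosing the sign that gains $\varrho$. Then \eqref{Phi} follows from \eqref{Sb}.

\emph{Step 4: the large sieve.} Remove the condition $(m,n)=1$ by M\"obius inversion, replacing $m,n$ by $g'm,g'n$. Group the terms of $\rho(g'm)$ according to the product $c$ of the primes that divide $c_1$ but not $g'$. This gives $\rho(g'm)=\sum_{c\mid m}\gamma_c$, with $c\le C$ square-free and $\gamma_c\preceq1$. Attach redundant smooth dyadic weights to $m$ and $n$, and insert the Fourier integral for $\Phi_\ell$. The sums over $m$ and $n$ are then of the form in Lemma \ref{lem:clos}, for $\Pi$ and $\wt\Pi$ respectively. Their coefficients do not depend on $e$, $\ell$ or $\psi$.

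Fix $k=(e,fg)$, for which there are $\preceq1$ choices, and restrict to $E\le e/k<2E$. Then $k\mid j$ and $j\asymp J:=kEL$, and each $j$ arises from $\preceq1$ pairs $(e,\ell)$. Let $\nu_a$ and $\nu_b$ be given by Lemma \ref{lem:clos}. By \eqref{Phi} and Cauchy's inequality, the contribution of these terms is
\[
\preceq\frac{\varrho D\min(T,U)}{UEJ}\,\nu_a(gg')\nu_b(gg')\,J\Theta U\,\big(EL+CM^{1-2/r}H^{2/r}\big)^{1/2}\big(EL+CN^{1-2/r}K^{2/r}\big)^{1/2}.
\]
This is largest when $E=1$. We have $DUL\le R\sqrt{HK}$ and
\[
DT\cdot CM^{1-2/r}H^{2/r}\ll QTR^{1-2/r}\sqrt{HK}\,(H/K)^{1/r},
\]
and similarly with $(M,H)$ and $(N,K)$ interchanged. Finally, $\sum_{g,g'}\nu_a(gg')\nu_b(gg')\preceq\|a\|\|b\|$. This proves the proposition.
\end{proof}

\section{A double Dirichlet series: proof of Theorem \ref{thm:main}}\label{s:mds}

Let $\boldsymbol\eta\in\cS_2(T,\Theta)$, and let $a,b$ be as in Section \ref{s:ds}. For $\re v$ large in terms of $\re u$, define
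\begin{align*}
Z(u,v):=\sum_q\frac{w(q)}{q^{1+v}}\sumstar_{\chi\,(q)}\int_\R\eta_{\fa(\chi)}(t)\,&L(\tfrac{1+u}2+it,\Pi\times\chi)L(\tfrac{1+u}2-it,\wt\Pi\times\overline\chi)\\
&\cdot\sum_{h,k}a_hb_k\chi(h)\overline\chi(k)(h/k)^{-it}\,dt,
\end{align*}
where $\fa(\chi)$ is the parity of $\chi$. We call the sum over $h,k$ the \emph{twist}.

For $\re u>1$ we open the $L$-functions. With $\mathbf a_u(m):=\sum_{m'h=m}\lambda^\circ(m')(m')^{-u/2}a_h$, and $\mathbf b_u$ defined similarly, we obtain
\[
Z(u,v)=\sum_\pm\sum_{m,n}\mathbf a_u(m)\mathbf b_u(n)F\Big(\pm\frac mn\Big)\sum_q\frac{w(q)}{q^{1+v}}\sumstar_{\chi\,(q)}\chi(\pm m)\overline\chi(n)=\cD(u,v)+\cO(u,v).
\]
Here $\cD$ collects the terms with $\pm m=n$. By \eqref{orth}, the character sum is at most $(q,m\mp n)$ in modulus. Hence
\begin{equation}\label{absO}
\cO(u,v)\ \text{ converges absolutely for }\re u>1,\ \re v>0 .
\end{equation}

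\subsection{The diagonal}

By multiplicativity,
\begin{equation}\label{diag}
\cD(u,v)=F(1)\sum_{h,k}a_hb_k\prod_{p\mid hk}c_p(o_p(k/h);u)\prod_{p\nmid hk}\Big\{c_p(0;u)+w_p\Big(\frac{(1-p^{-1-v})^2}{1-p^{-v}}-1\Big)\Big\}.
\end{equation}

\begin{lem}\label{lem:diag}
The quotient of $\cD(u,v)$ by $\zeta(v)L(1+u,\RS)$ is holomorphic in the region $\re u>-2/7$, $\re v>0$, $\re(u+v)>0$. It is $\preceq\|w\|_\epsilon^{O(1)}|F(1)|\,\mathcal N(a,b)$ there, locally uniformly in the real parts.
\end{lem}

\begin{proof}
Put $X=p^{-1-u}$, and multiply the factor at $p$ by $(1-p^{-v})/L_p(1+u,\RS)$. The result is $O(1)$ for $p\mid hk\fq$. For the other primes, $\mathsf L_p^{-1}=1+O(\sA(p)^2|X|)$ and $n_0/\mathsf L_p=1+O(\sA(p)^2|X|^2)$. So the result is
\[
1+O\Big(\sA(p)^2|X|^2+p^{-\re v}\big(\sA(p)^2|X|+p^{-1}+|w_p-1|\big)\Big).
\]
The product converges by \eqref{RSA}, and we bound the sum over $h,k$ trivially.
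\end{proof}

The root numbers of $\Pi\times\chi$ and its contragredient have product $1$. So for $\re u<2/7$, the functional equation gives $Z(u,v;\boldsymbol\eta)=\fq^{-u}Z(-u,v+ru;\boldsymbol\eta\fX_u)$. This yields a second decomposition $Z=\wt\cD+\wt\cO$, where
\[
\wt\cD(u,v):=\fq^{-u}\cD(-u,v+ru;\boldsymbol\eta\fX_u),\qquad\wt\cO(u,v):=\fq^{-u}\cO(-u,v+ru;\boldsymbol\eta\fX_u).
\]

\subsection{Analytic continuation}

Put $\varsigma:=v+ru/2$ and
\[
\cP_0(u,v):=u(v-1)(v+ru-1),\qquad\cP(u,v):=\cP_0(u,v)\zeta(1+v)\zeta(1+v+ru).
\]
For small $\delta>0$, let $\Omega_\delta$ be the region
\[
-\delta<\re u<3,\qquad\re v>20\delta,\qquad\re\varsigma>r/2-1+20\delta,
\]
and let $\wt\Omega_\delta$ be its image under $(u,v)\mapsto(-u,v+ru)$.

\begin{prop}\label{prop:cont}
The function $\cP_0\cO$ continues holomorphically to $\Omega_\delta$. Up to a factor of moderate growth, it satisfies
\begin{equation}\label{Obound}
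\cP_0\cO(u,v)\ll_\delta(THK)^{O(\delta)}\|w\|_{\delta}^{O(1)}\,\Theta\,\mathcal N(a,b)\,\big(T+T^{r(1-\re u)/2}\big).
\end{equation}
Moreover, $\mathcal R:=Z-\cD-\wt\cD$ is holomorphic on $\Omega_\delta\cap\wt\Omega_\delta$.
\end{prop}

\begin{proof}
Suppose first that $\re\varsigma$ is large. Put
\[
v_z:=\varsigma-rz/2,\qquad\mathcal K(z):=\cP(z,v_z)\,T^{r(z-u)/2}\,\frac{e^{(z-u)^2}}{z-u}.
\]
Apply Cauchy's formula to $\mathcal K(z)\cO(z,v_z)$ in the strip $-2\delta\le\re z\le4$. On the left edge, write $\cO=\wt\cO+\wt\cD-\cD$, and move the integral of $\wt\cO$ further left. With all functions evaluated at $(z,v_z)$, we obtain
\begin{equation}\label{cauchy}
2\pi i\,\cP\cO(u,v)=\int_{(4)}\mathcal K\,\cO\,dz-\int_{(-4)}\mathcal K\,\wt\cO\,dz-\int_{(-2\delta)}\mathcal K\,(\wt\cD-\cD)\,dz.
\end{equation}
The factor $\cP_0$ cancels the poles of $\cD$ and $\wt\cD$. By Lemma \ref{lem:diag}, the third integral is holomorphic on $\Omega_\delta$ and satisfies \eqref{Obound}.

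In the first integral, expand $\zeta(1+v_z)=\sum_cc^{-1-v_z}$. The other zeta factor is holomorphic and bounded for $\re z\ge0$. Insert smooth dyadic partitions $cq\asymp Q$, $m\asymp M$ and $n\asymp N$. Each piece of $\zeta(1+v_z)\cO(z,v_z)$ is entire. It equals $Q^{-1-v_z}(MN)^{-z/2}$ times a sum $\mathcal U$ with coefficients $a_hh^{z/2}$ and $b_kk^{z/2}$, and it vanishes unless $R\gg1$.

We may move the integral of each piece to any line $\re z=\sigma$ with $\max(\re u,0)<\sigma\le4$. Apply Proposition \ref{prop:U} with $B=\sigma/2$, and note that $(HK/MN)^{\sigma/2}\varrho=R^{-\sigma}$. Put $R_0:=(QT)^{r/2}$. Apart from the factor $\|w\|_\delta\Theta\mathcal N(a,b)$ and one of moderate growth, the piece contributes
\begin{equation}\label{piece}
\ll(QTRHK)^{2\delta}\,T^{-r\re u/2}\,Q^{-1-\re\varsigma}\,(R_0/R)^\sigma\big(R+QTR^{1-2/r}\big).
\end{equation}

In the second integral we expand the other zeta factor, which is $\zeta(1+v_{-z})$. We use the line $\re z=-\sigma$, where $2\delta\le\sigma\le4$. Lemma \ref{lem:test}(2) costs a factor $T^{r\sigma}$, whereas $\mathcal K$ now supplies $T^{-r\sigma/2}$ in place of $T^{r\sigma/2}$. So \eqref{piece} holds again.

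If $R\ge R_0$, take $\sigma=4$. If $R<R_0$, take $\sigma=\max(\re u,0)+\delta$ in the first integral and $\sigma=2\delta$ in the second. Since $QTR_0^{1-2/r}=R_0$, the product of the last two factors in \eqref{piece} is
\[
\ll R_0(R_0/R)^3\quad(R\geq R_0),\qquad\qquad\ll R_0+QTR_0^{\re u+3\delta}\quad(R<R_0).
\]
The sum over $M$ and $N$ is therefore
\[
\ll (THK)^{O(\delta)}Q^{15\delta}\big(Q^{r/2-1-\re\varsigma}T^{r(1-\re u)/2}+Q^{-\re v}T\big).
\]
The sum over dyadic $Q$ converges normally on $\Omega_\delta$. As $1/\zeta(1+v)$ and $1/\zeta(1+v+ru)$ are bounded there, the first two assertions follow. The same argument, applied to $\wt\cO$ in the strip $-4\le\re z\le2\delta$, continues $\cP_0\wt\cO$ to $\wt\Omega_\delta$.

By \eqref{absO}, $\cP_0\cO$ vanishes on an open part of the line $v=1$, and hence on all of that line in $\Omega_\delta$. Likewise $\cP_0\wt\cO$ vanishes on $v+ru=1$. Now $\mathcal R=\cO-\wt\cD=\wt\cO-\cD$. The first expression shows that $v=1$ is not a polar line of $\mathcal R$, and the second does the same for $v+ru=1$. Finally, for large $\re v$ the function $Z$ is regular at $u=0$. The residues of $\cD$ and $\wt\cD$ there cancel, since $\fX_\fa(0,t)=1$. So $\mathcal R$ has no poles.
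\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:main}

Fix a function $\varphi$ whose Fourier transform is smooth, compactly supported, and equal to $1$ near $0$. Let $\eta^\sharp(t):=\int_\R\eta(s)\varphi(t-s)\,ds$. Then $\eta^\sharp$ is entire, and Taylor's formula gives $\eta^\sharp-\eta\ll\Delta^{-A}(1+|t|/T)^{-A}$ on $\R$. Since $\Delta\ge(TQ)^\epsilon$, the convexity bound allows us to replace $\eta$ by $\eta^\sharp$.

Put $u=\alpha+\beta$ and $u_1=(\alpha-\beta)/2$, and shift the $t$-integrals by $iu_1$. This leads to the data
\[
a_h=\lambda_hh^{-1/2+u_1},\qquad b_k=\overline{\lambda_k}k^{-1/2-u_1},\qquad\eta_0(t)=\eta_1(t)=\eta^\sharp(t+iu_1).
\]
The derivatives of $\eta$ are supported on two intervals of length $\Delta$, so $\boldsymbol\eta\in\cS_2(T,T/\Delta)$. For a single parity we set one $\eta_\fa$ equal to $0$, and then $\boldsymbol\eta\in\cS_2(T,T)$.

Split $h$ and $k$ dyadically. Each piece of the left side of \eqref{new} equals
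\begin{equation}\label{mellin}
\frac1{2\pi i}\int_{(10)}\wt W(1+v)Q^{1+v}\mathcal R(u,v)\,dv .
\end{equation}
Move the line to $\re v=r/2-1+30\delta$. There we bound $\mathcal R=\cO-\wt\cD$ on $|u|=\delta/2$ by \eqref{Obound} and Lemma \ref{lem:diag}, and inside this circle by the maximum principle. Since $\mathcal N(a,b)\ll(TQ)^\theta\sum|\lambda_h|^2/h$, the theorem follows on taking $\delta$ small.\qed

\section{A second switching: proof of Theorem \ref{thm:sec}}\label{s:sec}

In this section $r=3$, $\fq=1$ and $w_p=p/(p-1)$, and the twist in $Z$ is trivial. We put $(u',v'):=(u+v,-v)$. At a prime $p$ we write $\sA=\sA(p)$ and
\[
P=p^{-1},\quad y=p^{-v},\quad\omega=Py,\quad\omega'=P/y,\quad X=p^{-1-u},\quad X'=Xy,\quad n_j=n_j(X).
\]

\subsection{Divisor switching as a functional equation}

Group the terms of $\cO$ by the value $x=\pm m/n$. This gives
\[
\cO(u,v)=\sum_{x\in\Q^\times\setminus\{1\}}F(x)\prod_pf_p(x),\qquad
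f_p(x):=\begin{cases}c_p(o_p(x);u)&\text{if }o_p(x)\ne0,\\ n_0+w_pR_p(x;v)&\text{if }o_p(x)=0.\end{cases}
\]
Here, with $\nu=o_p(1-x)$, formula \eqref{orth} gives
\[
R_p(x;v):=\sum_{j\ge1}\omega^j\sumstar_{\chi\,(p^j)}\chi(x)=-1+\frac{1-\omega}{1-y}\big(1-\omega-(1-P)y^{\nu+1}\big).
\]

Let $\re u>2$ and $\re v>-1/4$. At primes with $o_p(x)=\nu=0$, we have $f_p/(1-\omega)=1+O(p^{-7/4})$. For $x=\pm m/n$ in lowest terms, it follows that
\[
\prod_p\frac{f_p(x)}{1-\omega}\ll\sA(mn)(mn)^{-3/2+\epsilon}|m\mp n|^{1/4}.
\]
Hence $\zeta(1+v)\cO(u,v)$ is holomorphic and $\preceq T$ in this region.

We now multiply $f_p(x)$ by $|1-x|_p^{-v}|x|_p^{v/2}$. This factor is $y^{|j|/2}$ if $o_p(x)=j\ne0$, and is $y^{-\nu}$ on units. Both $y^{-\nu}f_p(x)$ and $R_p(x;v')$ are affine functions of $y^{-\nu}$. Comparing their slopes and their values at $\nu=0$, we find that on units
\[
y^{-\nu}f_p(x)=n_0+d_p+\frac{w_pS_p}{1-\omega'}R_p(x;v'),
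\]
where
\[
S_p:=(n_0-1)(1-y)+1-w_p\omega(1-\omega),\qquad d_p:=w_p\Big(\frac{S_p\omega'}{1-\omega'}-\omega\Big).
\]
Define
\begin{equation}\label{GE}
G_p:=\frac{w_pS_p}{1-\omega},\qquad E_p(Y):=\frac{1-\omega'}{1-\omega}\,\Lambda_p(Y;u')^{-1}\Big(d_p+\sum_jc_p(j;u)y^{|j|/2}Y^j\Big),
\end{equation}
and
\[
f_p'(x):=\frac{1-\omega'}{1-\omega}\,|1-x|_p^{-v}|x|_p^{v/2}f_p(x),\qquad F'(x):=|1-x|^{-v}|x|^{v/2}F(x).
\]
For $\re u>2$ and $-1/4<\re v<0$, the product formula gives
\begin{equation}\label{FE2}
\zeta(1+v)\,\cO(u,v)=\zeta(1-v)\,\cO',\qquad\cO':=\sum_{x\ne1}F'(x)\prod_pf_p'(x).
\end{equation}

By construction, $f_p'(x)$ is the coefficient of $Y^{o_p(x)}$ in $\Lambda_p(Y;u')E_p(Y)$, with $G_pR_p(x;v')$ added on units. Thus $\cO'$ is the off-diagonal series of Section \ref{s:mds} at the point $(u',v')$. Its test function is $F'$, its weight is $G(q)=\prod_{p\mid q}G_p$, and its twist is
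\begin{equation}\label{twist}
\prod_{p\nmid q}E_p\big(\chi(p)p^{-it}\big).
\end{equation}
The next lemma shows that this product converges absolutely.

\subsection{Local analysis}

We need two ranges of the variables:
\begin{itemize}
\item[(I)] $-1/4<\re v<0$ and $\re(3u+v)>1$. Equivalently, $0<\re v'<1/4$ and $\re(3u'+2v')>1$. This implies $\re u'>1/6$.
\item[(II)] $(u,v)=(1-2\tau,3\tau-1)$ with $1/4\le\re\tau\le0.51$. Here $u'=\tau$ and $3u+2v=1$.
\end{itemize}
In both ranges, $|X|\le p^{-0.98}$, $|X'|\le p^{-7/6}$, $|\omega|\le p^{-3/4}$ and $|\omega'|\le p^{-0.47}$. Put
\[
\varepsilon_p:=|\omega|+|\omega'|+\sA(|X|+|X'|).
\]
Then $\varepsilon_p\ll p^{-3/4}$ in (I), and $\varepsilon_p\ll p^{-0.47}$ in (II).

\begin{lem}\label{lem:loc}
We have $E_p(Y)=\sum_{|j|\le3}e_jY^j$. In both ranges,
\begin{gather*}
G_p=1+O\big(P+\sA^2(|X|+|X'|)\big),\qquad e_0=n_0+O(\sA^2p^{-7/6}),\\
e_{\pm1}\ll\sA|X'|^{1/2}\varepsilon_p,\qquad e_{\pm2}\ll\sA|X'|\varepsilon_p,\qquad e_{\pm3}\ll|X'|^{3/2}\varepsilon_p .
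\end{gather*}
\end{lem}

\begin{proof}
Since $\sA^2|X|\le p^{-1/4}$, we have $n_0=1+O(\sA^2|X|)$, and $n_j\ll\sA^j$ for $j=1,2$. Hence $S_p\ll1$ and $d_p\ll|\omega|+|\omega'|$. Also
\[
G_p=w_p\Big(\frac1{1-\omega}-w_p\omega\Big)+O\big(\sA^2(|X|+|X'|)\big),
\]
and the first term is $1+O(P+|\omega|^2)=1+O(P)$.

Put $Y_1=\sqrt{X'}\,Y$ and $\varphi_1=1-\lambda Y_1+\overline\lambda Y_1^2-Y_1^3$. By \eqref{rec},
\[
\varphi_1\sum_{j\ge0}n_jY_1^j=n_0+\psi_1,\qquad\psi_1:=(X^2\wt n_2-\overline\lambda X\wt n_1)Y_1+X\wt n_1Y_1^2 .
\]
The coefficients of $Y_1$ and $Y_1^2$ in $\psi_1$ are $O(\sA^2|X|)$ and $O(\sA|X|)$. Define $\varphi_2$ and $\psi_2$ by interchanging $\lambda$ with $\overline\lambda$ and $Y$ with $Y^{-1}$. Then $\Lambda_p(Y;u')^{-1}=\varphi_1\varphi_2$, and
\[
E_p=\frac{1-\omega'}{1-\omega}\Big\{n_0-n_0(1-\varphi_1)(1-\varphi_2)+\psi_1\varphi_2+\psi_2\varphi_1+d_p\varphi_1\varphi_2\Big\}.
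\]
The bounds for $e_j$ with $j\ne0$ can be read off. The constant term in braces is $n_0+d_p+O(\sA^2|X'|)$. Using $\omega\omega'=P^2$ and $y\omega'=P$, we find that
\[
(1-\omega')(n_0+d_p)=1-w_p\omega+(w_p-1)\omega'+(n_0-1)(1+O(P))+O(P^2).
\]
Division by $1-\omega$ gives $n_0+O(\sA^2p^{-7/6})$, as required.
\end{proof}

In the range (II), let $\mathsf x:=p^{\tau-1}$ and define
\begin{equation}\label{defA}
\fA(\tau):=\prod_p\fA_p(\tau),\qquad\fA_p(\tau):=\frac{1-P}{\mathsf L_p(\mathsf x)}\Big\{\sum_{|j|\le3}e_{-j}\,c_p(j;-\tau)+G_p(P-P^2-P^3)\Big\}.
\end{equation}
Here $c_p(j;-\tau)/\mathsf L_p(\mathsf x)$ means $\mathsf x^{j/2}N_j(\mathsf x)$, so each $\fA_p$ is holomorphic.

\begin{lem}\label{lem:A}
In the range (II), we have $\fA_p(\tau)=1+O(\sA^2p^{-7/6})$.
\end{lem}

\begin{proof}
We have $|\mathsf x|\le p^{-0.49}$, $X=\mathsf x^2$ and $X'\mathsf x=P^2$. By Lemma \ref{lem:loc} and the bound following \eqref{N01}, the terms with $j\ne0$ contribute $O(\sA^2P\varepsilon_p)$. The term $j=0$ gives
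\[
e_0N_0(\mathsf x)=\big(1+|\lambda|^2\mathsf x^2+O(\sA^4|\mathsf x|^4+\sA^2p^{-7/6})\big)\big(1-|\lambda|^2\mathsf x^2+O(\sA^2|\mathsf x|^3)\big)=1+O(\sA^2p^{-7/6}),
\]
since $\sA^2|\mathsf x|^4\le p^{5/7-1.96}$.

At most one of the numbers $|\alpha_i\overline{\alpha_j}|$ exceeds $\sA$, and $\sA|\mathsf x|\le1$. Hence $\mathsf L_p(\mathsf x)^{-1}=1+O(\sA^2|\mathsf x|)$, and the term with $G_p$ gives $P+O(\sA^2p^{-1.49})$. Multiplication by $1-P$ finishes the proof.
\end{proof}

\subsection{Analytic continuation and the new pole}

Let $(\eta_0',\eta_1')$ be the pair attached to $F'$, that is,
\[
\eta'_\fa(t)=\frac1{2\pi}\int_{\R^\times}F'(x)\operatorname{sgn}(x)^\fa|x|^{it}\frac{dx}{|x|}.
\]

\begin{prop}\label{prop:second}
Let $\boldsymbol\eta\in\cS_3(T,1)$. Then $(3u+2v-1)\zeta(1+v)\cO(u,v)$ continues holomorphically to the range (I). There it is $O(T^{1+\epsilon})$, up to a factor of moderate growth. At $(u,v)=(1-2\tau,3\tau-1)$ with $1/4<\re\tau<2/7$, its value is
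\begin{equation}\label{res}
\zeta(2-3\tau)L(1-\tau,\RS)\,\fA(\tau)\cdot\frac12\sum_\fa\int_\R\eta'_\fa(t)\fX_\fa(\tau,t)\,dt .
\end{equation}
\end{prop}

\begin{proof}
The region $\re u>2$ was treated above, so we may assume that $\re u<3$. Restrict the real parts to a compact subset of (I). We cut the series $\cO'$ of \eqref{FE2} into pieces to which Proposition \ref{prop:cont} applies.

\emph{The twist.} Put $E_p^+=\sum_{j=1}^3e_j\chi(p^j)p^{-ijt}$ and $E_p^-=\sum_{j=1}^3e_{-j}\overline\chi(p^j)p^{ijt}$. Whether or not $p$ divides $q$, the factor at $p$ in \eqref{twist} is
\[
(1+E_p^+)(1+E_p^-)+(e_0-1)\one_{p\nmid q}-E_p^+E_p^- .
\]
So \eqref{twist} is the sum, over coprime square-free $f_1$ and $f_2$, of
\[
\mu(f_2)\,\one_{(q,f_1)=1}\prod_{p\mid f_1}(e_0-1)\ \prod_\pm\Big(\prod_{p\mid f_2}E_p^\pm\prod_{p\nmid f_1f_2}(1+E_p^\pm)\Big).
\]
Let $a$ and $b$ be the coefficients of the two Dirichlet series in parentheses.

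For some $c>0$ we have $|X'|\le p^{-7/6-2c}$. Lemma \ref{lem:loc} gives
\[
\sigma_p:=\sum_{j\ne0}|e_j|^2p^{(4/3+c)|j|}\ll\sA^2p^{-7/6}+p^{-1-c},\qquad e_0-1\ll\sA^2p^{-7/6}.
\]
Both are summable over $p$. Hence $\sum|a_h|^2h^{4/3+c}\ll\prod_{p\mid f_2}\sigma_p$, and likewise for $b$. On dyadic pieces, $\mathcal N(a,b)\ll(HK)^{2/3}\|a\|\|b\|$. For small $\delta$, the sum of $(HK)^{O(\delta)}\mathcal N$ over all dyadic pieces is therefore $\ll\prod_{p\mid f_2}\sigma_p$.

The weight $G$ is admissible by Lemma \ref{lem:loc}. The condition $(q,f_1)=1$ multiplies its norm by at most $\prod_{p\mid f_1}3$. So the bounds \eqref{Obound} are summable over $H,K,f_1,f_2$.

\emph{The test function.} By a smooth partition of unity, write $F'=\sum_UF'_U$ with $U=1,2,4,\dots$. For $U>1$, the function $F'_U$ is supported where $x>0$ and $|\log x|\asymp1/U$. The function $F_1'$ contains the rest.

By Lemma \ref{lem:test}(1) and \eqref{Sb}, the $j$-th derivative of $F_U'(\pm e^\xi)$ is
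\[
\ll T^{1+\epsilon}U^{j-\re v'}e^{-5|\xi|/2},
\]
up to a factor of moderate growth. So $F'_U$ is $T^{1+\epsilon}U^{-1-\re v'}$ times the function attached to a pair in $\cS_2(U,1)$. Summing \eqref{Obound} over $U$ gives
\[
T^{1+\epsilon}\sum_UU^{O(\delta)}\big(U^{-\re v'}+U^{(1-\re(3u'+2v'))/2}\big)\ll T^{1+\epsilon}.
\]
All the data are holomorphic in $(u,v)$. Also $\cP_0(u',v')=u'(v'-1)(3u+2v-1)$, and $u'(v'-1)\neq0$ in (I). This proves the continuation and the bound.

\emph{The residue.} Truncate \eqref{twist} to $p\le p_0$, and take a single $F_U'$. By Proposition \ref{prop:cont}, the corresponding function $\cP_0(\cO-\wt\cD)$ vanishes on the line $v'+3u'=1$ near $u'=0$. By continuation along the line, it vanishes there for $0<\re u'<2/7$. So the value of $(v'+3u'-1)\cO$ at $u'=\tau$ is the residue of \eqref{diag} at $(-\tau,1)$ in the second variable, with the test functions multiplied by $\fX_\fa(\tau,\cdot)$.

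Since $(1-P^2)^2/(1-P)-1=P-P^2-P^3$, the arithmetic part of this residue is $L(1-\tau,\RS)$ times the product \eqref{defA}, with $E_p$ replaced by $1$ for $p>p_0$. Let $p_0\to\infty$. The series converge by the bounds above, and the Euler products converge by Lemmas \ref{lem:diag} and \ref{lem:A}. Finally we sum over $U$. This is permitted because the pair attached to $F'_U$ has $L^1$-norm $\ll T^{1+\epsilon}U^{-\re v'}$. Now \eqref{FE2} gives \eqref{res}.
\end{proof}

\begin{rem}\label{rem:w}
For $w_p=1$, the same computation gives $G_p=1-p^{-1-v}+\cdots$, which is not admissible when $\re v<0$. This is why Theorem \ref{thm:sec} uses the weight $q/\phi(q)$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:sec}}

We first remove the nearest poles of the gamma factors. Put $u_0=2\alpha$ and
\[
\mathcal Q(z,t):=\prod_{\fa,j}\prod_{k=0}^1T^{-2}\big(\tfrac{1-z}2+2k+\mu_{j,\fa}+it\big)\big(\tfrac{1-z}2+2k+\overline{\mu_{j,\fa}}-it\big).
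\]
On the support of $\eta$ we have $|\mathcal Q(u_0,t)|\asymp1$. In $Z(z,v)$ we use, for both parities, the test function
\[
\eta^{[z]}:=\big(\eta/\mathcal Q(u_0,\cdot)\big)^\sharp\,\mathcal Q(z,\cdot).
\]
As in Section \ref{ss:main}, replacing $\eta$ by $\eta^{[u_0]}$ causes a negligible error. The pair $\boldsymbol\eta^{[z]}$ lies in $\cS_3(T,1)$. For $\re z\le0$, the function $\mathcal Q\fX_\fa$ has no poles in $|\im t|\le4$. So the proof of Lemma \ref{lem:test}(2) shows that $T^{3\re z}\boldsymbol\eta^{[z]}\fX_z\in\cS_3(T,1)$ as well. The constants have moderate growth in $z$.

Formula \eqref{cauchy} remains valid, since $\eta^{[z]}$ is a polynomial in $z$. For $\re\varsigma$ large, move its first contour to $\re v_z=-1/4+\delta$, and its second to $\re v_{-z}=-1/4+\delta$. The formula then holds for all $u$ between $\re z=-2\delta$ and the first contour. Take $v_z$ and $v_{-z}$ as the variables of integration, and multiply by $2\varsigma-1=3z+2v_z-1$.

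Since $3z+v_z=2\varsigma-v_z$, Proposition \ref{prop:second} applies to both integrands as long as $\re\varsigma>3/8+\delta$. Lemma \ref{lem:diag} applies to the third. Hence $(2\varsigma-1)\cP\cO$ is holomorphic in the convex region
\[
\re u>-2\delta,\qquad\re v>-1/4+\delta,\qquad\re\varsigma>3/8+\delta .
\]

Let $u=u_0$ and $\re\varsigma=3/8+2\delta$. The two moved contours are then at $|\re z|=5/12+O(\delta)$. Up to factors $T^{O(\delta)}$ and factors of moderate growth, they contribute $T\cdot T^{5/8}$ and $T\cdot T^{5/4}\cdot T^{-5/8}$. The diagonal terms are smaller. So $\mathcal R(u_0,v)\ll T^{13/8+O(\delta)}\log TQ$ on this line, up to moderate growth.

Move the contour in \eqref{mellin} to this line. The new integral gives the error term. By Proposition \ref{prop:cont}, the only pole crossed is at $\varsigma=1/2$, that is, at $v=3\tau-1$. The residue of $\mathcal R$ there is $1/(2\zeta(3\tau))$ times the analytic continuation of \eqref{res} to $\tau=1/2-\alpha$.

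It remains to continue the integral in \eqref{res}. The function $F$ attached to $\eta^{[1-2\tau]}$ is smooth and compactly supported in $(0,\infty)$. So both $\eta_\fa'$ equal
\[
\eta'(y)=\frac1{2\pi}\int_\R F(e^\xi)\,|2\sinh(\xi/2)|^{1-3\tau}e^{iy\xi}\,d\xi .
\]
This is entire in $y$ and holomorphic for $\re\tau<2/3$. In horizontal strips it is $O_{T,\tau}((1+|y|)^{3\re\tau-2})$. The integrand $\eta'(y)\fX_\fa(\tau,y)$ therefore decays like $|y|^{-2}$. So the integral continues meromorphically when we indent the path to separate the two series of poles.

Since $5/14-1/4<1/8$, the path for $\tau=1/2-\alpha$ can be taken as in \eqref{defJ}, at distance $\gg|\alpha|$ from the poles. For $0<\re v<1$ and $|\im t|<\re v/2$, the beta integral gives
\[
\frac1{2\pi}\int_\R|2\sinh(\xi/2)|^{-v}e^{-it\xi}\,d\xi=\mathcal H_v(t).
\]
Thus $\eta'(y)=\int\eta^{[u_0]}(t)\mathcal H_{3\tau-1}(t-y)\,dt$, and the last factor in \eqref{res} continues to $\int\eta^{[u_0]}J_\tau$. Since $J_\tau\ll(\log TQ)^{O(1)}$, we may replace $\eta^{[u_0]}$ by $\eta$.\qed

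\subsection{Positivity: proof of Corollary \ref{cor:opt}}

For a symmetric square lift, \cite{KS} gives $\sA(p)\le p^{7/32}$ and $\re\mu_{j,\fa}\ge-7/32$. Since $7/32<1/4$, the path in \eqref{defJ} is the real line for $\tau$ near $1/2$. Both $\cE_{\alpha,\alpha}(1,1)$ and the main term of Theorem \ref{thm:sec} are then holomorphic in $\alpha$. By the maximum principle, the theorem holds for all $\alpha\ll1/\log Q$.

Take $\tau=1/2$, so that $u=0$ and $v=1/2$. Then $S_p\ge1-w_p/4\ge1/2$ and $\omega'=p\omega$, whence $d_p>0$ and $G_p>0$. On $|Y|=1$, the functions $\Lambda_p(Y;0)$ and $\Lambda_p(Y;\pm1/2)$ are positive. The sum over $j$ in \eqref{GE} is a Poisson integral of $\Lambda_p(Y;0)$, so $E_p>0$ on $|Y|=1$. The sum over $j$ in \eqref{defA} is the mean of $E_p(Y)\Lambda_p(Y;-1/2)$ over this circle. Also $\mathsf L_p(p^{-1/2})>0$. Hence $\fA(1/2)>0$.

By Stirling's formula, $\mathcal H_v(t)=\pi^{-1}\Gamma(1-v)\sin(\pi v/2)\,t^{v-1}(1+O(1/t))$ for large $t$, and $\fX_\fa(\tau,y)\ll(1+|y|)^{-3\re\tau}$. Splitting \eqref{defJ} at $|y|=t/2$, we obtain for $t\asymp T$ that
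\[
J_\tau(t)=\frac{1+o(1)}{2\sqrt{2\pi}}\,t^{-1/2-3\alpha}\sum_\fa\int_\R|\gamma_\fa(3/4+iy)|^2dy .
\]
Now $\zeta(1/2)<0$ and $Q^{11/8}T^{9/8}\le Q^{3/2-1/80}$, which gives the asymptotic formula. The lower bound follows because $L(s,\RS)$ vanishes to finite order, if at all, at $s=1/2$.\qed

\section{Levinson's method: proof of Corollaries \ref{cor:intro} and \ref{cor:lev}}\label{s:lev}

Take $T=Q^\varpi$, $\Delta=T/\log T$ and $w(q)=\one_{(q,\fq)=1}$. Use the mollifier of \cite{CKLT}, of length $(TQ)^\theta$, whose coefficients satisfy $\lambda_h\ll|\mu_\Pi(h)|$.

We quote the following from \cite[Section 13]{CKLT}. For any $\theta<1$, the mollified main terms are evaluated there without Hypothesis $(\Pi^4)$. Levinson's inequality then yields the proportion $\kappa(\theta/r)-o(1)$, provided that the mollified error term saves a power over $TQ^2$. The hypothesis and the restriction on $\varpi$ are used only to secure this proviso. The main terms for the two parities agree up to a negligible error, by the proof of Lemma \ref{lem:test}(2).

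The main terms of \cite{CKLT} are contour integrals in an auxiliary variable $s$, with Gaussian decay, whose residue at $s=0$ is our $\mathcal C^0$. Their kernel cancels the Rankin--Selberg pole, so we may move to $\re s=-\delta$. Put $h'=h/(h,k)$ and $k'=k/(h,k)$. On the new line, up to moderate growth,
\[
\mathcal L^{(q)}_{\alpha+s,\beta+s}(h,k)\preceq\sA(h'k')(h'k')^{-1/2+\delta}.
\]
The conductor and gamma factors contribute $(TQ)^{-r\delta}$. By Cauchy's inequality and \eqref{RSA}, the two forms of the mollified main term differ by $\preceq TQ^2(TQ)^{(2\theta-r)\delta}$, which saves a power.

Finally, $\sum|\lambda_h|^2/h\preceq1$ by \eqref{RSA}. So Theorem \ref{thm:main} secures the proviso when $(1+\varpi)(r/2+\theta)<2+\varpi$, that is, when
\[
\theta<\frac{1-\varpi}{2(1+\varpi)}\quad(r=3),\qquad\qquad\theta<\frac1{1+\varpi}\quad(r=2).
\]
The function $\kappa$ is lower semicontinuous, being a supremum of continuous functions. Letting $\theta$ tend to these limits proves both corollaries.\qed

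\begin{thebibliography}{CFKLT}

\bibitem[AF]{AF} L. Alp\"oge and R. Furman, More than two thirds of the zeta zeros are simple and on the critical line, arXiv:2608.13637.

\bibitem[BB]{BB} V. Blomer and F. Brumley, On the Ramanujan conjecture over number fields, \emph{Ann. of Math.} 174 (2011).

\bibitem[B\v C]{BC} S. Baluyot and M. \v Cech, Multiple Dirichlet series predictions for moments of $L$-functions: unitary, symplectic and orthogonal examples, arXiv:2501.12529.

\bibitem[BH]{BH} C. J. Bushnell and G. Henniart, An upper bound on conductors for pairs, \emph{J. Number Theory} 65 (1997).

\bibitem[\v Ce]{Ce} M. \v Cech, The Ratios conjecture for real Dirichlet characters and multiple Dirichlet series, \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem[CFKLT]{CFKLT} J. B. Conrey, D. W. Farmer, C.-H. Kwan, Y. Lin and C. L. Turnage-Butterbaugh, Short mollifiers of the Riemann zeta-function, preprint (2025).

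\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, Integral moments of $L$-functions, \emph{Proc. London Math. Soc.} 91 (2005).

\bibitem[CIS12]{CIS12} J. B. Conrey, H. Iwaniec and K. Soundararajan, The sixth power moment of Dirichlet $L$-functions, \emph{Geom. Funct. Anal.} 22 (2012).

\bibitem[CIS13]{CIS13} J. B. Conrey, H. Iwaniec and K. Soundararajan, Critical zeros of Dirichlet $L$-functions, \emph{J. reine angew. Math.} 681 (2013).

\bibitem[CIS19]{CIS19} J. B. Conrey, H. Iwaniec and K. Soundararajan, The mean square of the product of a Dirichlet $L$-function and a Dirichlet polynomial, \emph{Funct. Approx. Comment. Math.} 61 (2019).

\bibitem[CKLT]{CKLT} J. B. Conrey, C.-H. Kwan, Y. Lin and C. L. Turnage-Butterbaugh, Critical zeros and unconditional mean value theorems for twisted PGL(2) and PGL(3) $L$-functions, arXiv:2607.00282.

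\bibitem[CLMR]{CLMR} V. Chandee, X. Li, K. Matom\"aki and M. Radziwi\l\l, The eighth moment of Dirichlet $L$-functions II, \emph{Duke Math. J.} 173 (2024).

\bibitem[Con]{Con} J. B. Conrey, More than two fifths of the zeros of the Riemann zeta function are on the critical line, \emph{J. reine angew. Math.} 399 (1989).

\bibitem[DGH]{DGH} A. Diaconu, D. Goldfeld and J. Hoffstein, Multiple Dirichlet series and moments of zeta and $L$-functions, \emph{Compositio Math.} 139 (2003).

\bibitem[DW]{DW} A. Diaconu and I. Whitehead, On the third moment of $L(\frac12,\chi_d)$ II: the number field case, \emph{J. Eur. Math. Soc.} 23 (2021).

\bibitem[Gal]{Gal} P. X. Gallagher, A large sieve density estimate near $\sigma=1$, \emph{Invent. Math.} 11 (1970).

\bibitem[KS]{KS} H. Kim and P. Sarnak, Refined estimates towards the Ramanujan and Selberg conjectures, appendix to a paper of H. Kim, \emph{J. Amer. Math. Soc.} 16 (2003).

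\bibitem[Lam]{Lam} Y. Lamzouri, A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line, arXiv:2609.02882.

\bibitem[Lev]{Lev} N. Levinson, More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$, \emph{Adv. Math.} 13 (1974).

\bibitem[Sel]{Sel} A. Selberg, On the zeros of Riemann's zeta-function, \emph{Skr. Norske Vid. Akad. Oslo I} (1942), no. 10.

\bibitem[Sh]{Sh} P. Sharma, A mixed moment of $GL(3)$, $GL(2)$ and $GL(1)$ $L$-functions, arXiv:2612.43183.

\end{thebibliography}

\end{document}
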